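# Viscous centre modes: the Batchelor vortex is unstable at every swirl number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computations of Fabre and Jacquin (2004) and formal asymptotics of Le Dizès and Fabre (2007) predict that a vortex with axial flow is unstable at high Reynolds number, however strong its swirl. We prove this for analytic vortex columns under explicit generic conditions, in the whole space and in a no-slip pipe. We construct the unstable eigenvalues and determine their asymptotics through order $\nu^{1/2}$. The growth rate is of order $\nu^{1/3}$. In particular, the Batchelor trailing vortex is unstable at small viscosity for every swirl number $q>0$, and for $q\ge2$ it is unstable whenever $\mathrm{Re}\ge Cq^3$.

## 1. Introduction

### 1.1 The problem

Let $0<R\le\infty$. A *vortex column* in the cylinder $\{r<R\}$ is a field
$$U=r\Omega(r)e_\theta+W(r)e_z .$$
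We assume that $\Omega$ and $W$ are real, even and real-analytic on $[-R,R]\cap\mathbb R$. If $R=\infty$, we also assume that $r\Omega$ is bounded, that $W$ has a finite limit, and that the first two derivatives of $r\Omega$ and $W$ tend to $0$.

We call $\lambda$ an *eigenvalue with wavenumbers* $(m,k)\in\mathbb Z\times\mathbb R$ if
$$\lambda u+U\cdot\nabla u+u\cdot\nabla U+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0 \tag{1.1}$$
has a smooth solution $u\neq0$ whose cylindrical components are functions of $r$ times $e^{i(m\theta+kz)}$. We require that $u$ be $H^2$ on cross-sections, and that $u=0$ at $r=R$ if $R<\infty$. The column is *unstable* if some eigenvalue has positive real part.

The main example is the Batchelor vortex, the standard model of an aircraft trailing vortex:
$$\Omega=q\,\frac{1-e^{-r^2}}{r^2},\qquad W=e^{-r^2},\qquad R=\infty. \tag{1.2}$$
Its Reynolds number is $1/\nu$. For large $q$ it is a Lamb–Oseen vortex carrying a weak axial jet.

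### 1.2 Previous results

**Rigorous results.** Albritton and Ożański [AO] constructed the inviscid ring modes of Leibovich and Stewartson. They proved that (1.2) is unstable for the Euler equations when
$$0<q<\frac{\log2}{\sqrt{1-\log 2}}\approx1.251 .$$
To my knowledge, no instability of (1.2), viscous or inviscid, has been proved for larger $q$. Without the jet, the Lamb–Oseen column is spectrally stable for the Euler equations (Gallay–Smets [GS]). Li, Zhang and Zhang [LZZ] proved its viscous stability with the optimal decay rate.

**Formal and numerical results.** Inviscid instability of (1.2) is believed to end at $q\approx2.31$ [Hea]. Fabre and Jacquin [FJ] computed viscous unstable modes near the axis up to $q\approx7$, and predicted that they exist for every $q$. Stewartson, Ng and Brown [SNB] had described similar *viscous centre modes* in swirling Poiseuille flow.

Using matched asymptotics, Le Dizès and Fabre [LF] derived an instability criterion and an eigenvalue expansion for general vortices. The neutral curves, with critical swirl of order $\nu^{-1/3}$, were studied in [FL]. I know of no rigorous construction of these modes for any flow.

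### 1.3 New results

Given $(m,k)$, define
$$
\begin{gathered}
\Lambda=m\Omega+kW,\quad \sigma=\Lambda-\Lambda(0),\quad Z=2\Omega+r\Omega',\quad N=m^2+k^2r^2,\quad \tau=\frac{2mk}{N},\\
E=2k\Omega,\quad G=kZ-\frac{mW'}r,\quad F=\frac{mZ'}r+kr\Big(\frac{W'}r\Big)',\quad P=F-\tau G,\\
V=\frac{N-\frac14}{r^2}-\frac{2k^2}N+\frac{3k^4r^2}{N^2},\qquad Q=V+\frac P\sigma-\frac{EG}{\sigma^2}.
\end{gathered}
$$
Values at $R=\infty$ are understood as limits. We use three hypotheses.

- **(H1)** $E(0)G(0)=-h^2$ with $h>0$, and $b:=\sigma''(0)/2>0$.
- **(H2)** $\sigma(R)\ne0$, and the zeros of $\sigma$ in $(0,R)$, if any, are simple.
- **(H3)** Let $\psi_*\neq0$ solve $\psi''=Q\psi$ with $\psi_*(R)=0$. Continue it towards the axis, passing below the zeros of $\sigma$ where $\sigma'>0$ and above those where $\sigma'<0$. Then $\psi_*$ is unbounded as $r\downarrow0$.

Hypothesis (H1) is the criterion of [LF]. It forces $mk\ne0$. The case $b<0$ reduces to $b>0$ by complex conjugation. Hypothesis (H3) is an inviscid non-resonance condition, which we verify in all the applications.

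**Theorem 1.** *Assume (H1)–(H3). For every integer $n\ge0$ and all sufficiently small $\nu>0$, there is an eigenvalue with wavenumbers $(m,k)$ satisfying*
$$\lambda_n=-i\Lambda(0)+3\Big(\frac{h^2\nu}4\Big)^{1/3}e^{-i\pi/3}-(2n+1)\sqrt{3b\nu}\;e^{i\pi/4}+o(\nu^{1/2}). \tag{1.3}$$
*In particular, $\operatorname{Re}\lambda_n\sim\frac32(h^2\nu/4)^{1/3}>0$.*

*For fixed $n_0\ge1$ and small $\nu$, the only eigenvalues with these wavenumbers within distance $2n_0\sqrt{3b\nu}$ of the sum of the first two terms are $\lambda_0,\dots,\lambda_{n_0-1}$. Each has a one-dimensional eigenspace.*

**Theorem 2 (Batchelor vortex).**

(a) *For every $q>0$, every $m\le-1$ and every $0<k<|m|\min(q/2,1/q)$, Theorem 1 applies to (1.2), with*
$$h^2=4kq(|m|-kq),\qquad b=|m|q/2-k .$$
*Thus, for each $q>0$, the vortex is unstable for all sufficiently small $\nu$.*

(b) *There is an absolute constant $C$ such that, whenever $q\ge2$ and $1/\nu\ge Cq^3$, there is an eigenvalue with $(m,k)=(-1,1/(2q))$ and $\operatorname{Re}\lambda\ge\nu^{1/3}/2$.*

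For $q\ge\sqrt2$, part (a) covers, up to conjugation, all wavenumbers with $E(0)G(0)<0$.

**Theorem 3 (other vortices).**

(a) *Suppose that $\Omega(0)\ne0$, $W''(0)\ne0$, and $(\Omega,W)(r)\ne(\Omega,W)(0)$ for $0<r\le R$. Then Theorem 1 applies for infinitely many $(m,k)$. Hence the column is unstable for all sufficiently small $\nu$.*

(b) *Consider Poiseuille flow in a rotating pipe: $R=1$, $W=1-r^2$ and $\Omega\equiv\Omega_0>0$. Theorem 1 applies for all $m\ge1$ and $-m/\Omega_0<k<0$, with $h^2=4|k|\Omega_0(m-|k|\Omega_0)$ and $b=|k|$.*

As in [FJ, LF], the base flow in (1.1) is frozen: it is a steady solution with force $-\nu\Delta U$. In Theorem 3(b) this force is just the constant driving pressure gradient. We do not treat the diffusing vortex, and we do not claim that the modes (1.3) are the most unstable ones.

### 1.4 Method

The key idea comes from [LZZ], which builds on [GGN, LWZ]. One rotates the radius into the complex plane, approximates by a complex harmonic oscillator, and shows that the oscillator's eigenvalues persist.

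The following heuristic explains (1.3) and is not used in the proof. Near the axis, a wave of radial wavenumber $\ell$ satisfies
$$\lambda+i\Lambda(0)=-ibr^2+h/\ell-\nu\ell^2 .$$
The right side is stationary at $r=0$, $\ell=(h/2\nu)^{1/3}e^{i\pi/3}$. Its quadratic part there is a harmonic oscillator.

We must therefore rotate $r$ by $-\pi/3$. This cannot be done globally, because Gaussians grow on that ray. We use a contour that spirals back to the real axis. We also replace the Riesz projections of [LZZ] by a $3\times3$ determinant and Rouché's theorem. At the other zeros of $\sigma$, the contour follows Lin's rule, as in [JW].

## 2. Reduction to a system of ODEs

We use helical variables of the kind introduced for pipe flow in [BD]. For a field $f$ with wavenumbers $(m,k)$, set
$$\psi[f]=irf_r,\qquad v[f]=mf_z-krf_\theta .$$
Then
$$\psi[\operatorname{curl}f]=-v[f],\qquad v[\operatorname{curl}f]=\frac mr(rf_\theta)'+krf_z'-\frac{iN}rf_r. \tag{2.1}$$
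A divergence-free field $u$ is determined by $\hat\psi=\psi[u]$ and $\hat v=v[u]$:
$$u_r=-\frac{i\hat\psi}r,\qquad u_\theta=\frac{m\hat\psi'-kr\hat v}N,\qquad u_z=\frac{kr\hat\psi'+m\hat v}N. \tag{2.2}$$
By (2.1), the curl acts as $(\hat\psi,\hat v)\mapsto(-\hat v,\hat w)$, where
$$\hat w=\mathcal L\hat\psi-\tau\hat v,\qquad \mathcal L=\frac Nr\,\partial_r\,\frac rN\,\partial_r-\frac N{r^2}.$$

Put $\mu=\lambda+i\Lambda(0)$ and $\gamma=\mu+i\sigma$. Equation (1.1) says that
$$f=\gamma u+(-2\Omega u_\theta,\ Zu_r,\ W'u_r)+\nu\operatorname{curl}^2u$$
is a gradient. By (2.1) and (2.2), applied to $\operatorname{curl} f$, this is equivalent to $v[f]=v[\operatorname{curl}f]=0$. These two equations read
$$
\begin{aligned}
\gamma\hat v+iG\hat\psi&=\nu(\mathcal L\hat v+\tau\hat w),\\
\gamma\hat w-iF\hat\psi-iE\hat v&=\nu\mathcal L\hat w-\nu\tau(\mathcal L\hat v+\tau\hat w).
\end{aligned}
$$
In the second equation, the terms $\gamma'\hat\psi'$ and $-i\Lambda'\hat\psi'$ have cancelled.

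Now write $(\hat\psi,\hat v,\hat w)=(N/r)^{1/2}(\psi,v,w)$. This turns $\mathcal L$ into $\partial_r^2-V$, and we obtain
$$
\begin{aligned}
\psi''&=V\psi+w+\tau v,\\
v''&=Vv+\nu^{-1}(\gamma v+iG\psi)-\tau w,\\
w''&=Vw+\nu^{-1}\big(\gamma w+(\tau\gamma-iE)v-iP\psi\big).
\end{aligned}\tag{2.3}
$$

**The axis.** Apart from the scalar term $(m^2-\frac14)/r^2$ in $V$, the coefficients are even and analytic at $0$. By Frobenius' method, the solutions of the form $r^{|m|+1/2}$ times an even analytic vector form a three-dimensional space. We call them *regular*.

All other solutions have size $r^{1/2-|m|}$, so they cannot come from a smooth $u$. Conversely, for a regular solution, (2.2) shows that $u_r\pm iu_\theta$ and $u_z$ are even analytic multiples of $r^{|m\pm1|}$ and $r^{|m|}$. Hence $u$ is smooth.

**The outer boundary.** If $R<\infty$, call a solution *admissible* if $\psi=\psi'=v=0$ at $R$. By (2.2), this is the no-slip condition.

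If $R=\infty$, call a solution admissible if it decays exponentially. The coefficient matrix of (2.3) tends to a triangular matrix with eigenvalues $k^2$ and $k^2+\gamma(\infty)/\nu$ (twice). For $\operatorname{Re}\mu>0$, none of these lies in $(-\infty,0]$. The system therefore has an exponential dichotomy of rank three [Co], and non-admissible solutions grow exponentially. So admissibility is equivalent to the $H^2$ condition at infinity.

In both cases the admissible solutions form a three-dimensional space that depends holomorphically on $\mu$. For $R=\infty$, holomorphy follows from the usual construction by contraction on a half-line.

Thus, for $\operatorname{Re}\mu>0$, **$\lambda$ is an eigenvalue exactly when some nonzero solution of (2.3) is both regular and admissible.** Solutions continue analytically in $r$, so we may test this at a complex point.

**Normalisation.** Measure lengths in units of $L=h/(2b)$ and rates in units of $T=h^2/(4b)$. This gives a vortex column with $h=2$, $b=1$ and viscosity $16b^3\nu/h^4$. Formula (1.3) is invariant under this scaling.

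Until Section 6 we assume $h=2$ and $b=1$, and write
$$\nu=\varepsilon^6,\qquad \delta=\varepsilon^{1/2},\qquad \omega=e^{i\pi/3},\qquad \mu=\varepsilon^2\omega^{-1}(3+\varepsilon\zeta),\qquad |\zeta|\le M:=2\sqrt3\,n_0.$$
We must show that the eigenvalues correspond to $\zeta=\zeta_n+o(1)$, where
$$\zeta_n=(2n+1)\sqrt3\,e^{-5\pi i/12}.$$
We first choose a small $t_0$ and a large $X$, then a large $S$, and finally let $\varepsilon\to0$. All estimates are uniform in $|\zeta|\le M$.

## 3. Admissible solutions along a complex contour

### 3.1 The contour

Let $\varsigma\ge0$ be a smooth cutoff, compactly supported in $(0,R)$ and equal to $1$ near the finitely many zeros of $\sigma$ in $(0,R)$. For a small fixed $\vartheta>0$, let $\Gamma$ be the curve
$$r(t)=t-i\vartheta\varsigma(t)\sigma'(t),\qquad 0<t<R .$$
A dot denotes $d/dt$, and a prime denotes $d/dr$. On $\Gamma$,
$$i\sigma(r(t))=i\sigma(t)+\vartheta\varsigma(t)\sigma'(t)^2+O(\vartheta^2\varsigma(t)^2).$$
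Hence $\sigma\ne0$ on $\Gamma$, and
$$|\arg(i\sigma)|\le\pi/2+O(\vartheta),\qquad \arg\dot r=O(\vartheta). \tag{3.1}$$

By (H3), there are arbitrarily small $t_0>0$ with
$$\operatorname{Re}(\bar\psi_*\psi_*')(t_0)<0. \tag{3.2}$$
Take such a $t_0$ to the left of $\operatorname{supp}\varsigma$. On $(0,t_0]$, replace $\Gamma$ by $r(t)=te^{-i\phi(t)}$, where $\phi$ is smooth and
$$0\le\phi\le\frac\pi3,\qquad \phi=\frac\pi3\ \text{near }0,\qquad \phi=0\ \text{for }t\ge\frac{t_0}2,\qquad |t\dot\phi|\le\frac1{10}.$$
Such a $\phi$ exists because $\int_0dt/t$ diverges.

### 3.2 Slow and fast variables

Let $\kappa=(\gamma/\nu)^{1/2}$ be the principal root. Given a weight $\Theta(t)>0$, put
$$\chi=\psi'-\frac{w'}{\kappa^2},\qquad p_\pm=\Big(v+\frac{iG\psi}\gamma\pm\frac{v'}\kappa,\ \ \frac w\kappa\pm\frac{w'}{\kappa^2}\Big),$$
and set $p=(p_+,p_-)$ and $Y=(\Theta\psi,\chi,p)$. Define the Hermitian form
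$$\mathcal E=\operatorname{Re}(e^{-2i\phi}\bar\psi\chi)+\Theta^{-1}\big(|p_+|^2-|p_-|^2\big).$$

**Lemma 4.** *Suppose that on some part of the contour $\Theta\le|\kappa|$ and*
$$|\tau|+\frac{|E|+|G|+|\gamma'|}{|\gamma|}+\frac{|\dot\Theta|}{\Theta}\lesssim\Theta,\qquad |V|+\Big|\frac P\gamma\Big|+\Big|\Big(\frac G\gamma\Big)'\Big|\lesssim\Theta^2. \tag{3.3}$$
*Put $Q_\mu=V+iP/\gamma+EG/\gamma^2$. Then every solution of (2.3) satisfies there*
$$\psi'=\chi+O(|p|),\qquad \chi'=Q_\mu\psi+O(\Theta|p|),\qquad p_\pm'=\pm\kappa p_\pm+O(\Theta|Y|), \tag{3.4}$$
*and*
$$
\begin{aligned}
\dot{\mathcal E}={}&\operatorname{Re}(e^{-2i\phi}\bar{\dot r})|\chi|^2+\operatorname{Re}(e^{-2i\phi}\dot rQ_\mu)|\psi|^2+\frac{2\operatorname{Re}(\kappa\dot r)}\Theta|p|^2\\
&+O\big(|p||Y|+|\dot\phi||\psi||\chi|\big).
\end{aligned}\tag{3.5}
$$

*Proof.* The four quantities
$$\tilde v=v+iG\psi/\gamma,\qquad v'/\kappa,\qquad w/\kappa,\qquad w'/\kappa^2$$
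are $O(|p|)$. Hence $\psi'=\chi+O(|p|)$, and both $v$ and $\psi'$ are $O(|Y|)$. Also $\kappa'/\kappa=\gamma'/(2\gamma)$. By (2.3),
$$
\begin{aligned}
\tilde v'&=\kappa\,\frac{v'}\kappa+\Big(\frac{iG\psi}\gamma\Big)',\\
\Big(\frac{v'}\kappa\Big)'&=\kappa\tilde v+\frac{Vv-\tau w}\kappa-\frac{\gamma'}{2\gamma}\frac{v'}\kappa,\\
\Big(\frac w\kappa\Big)'&=\kappa\,\frac{w'}{\kappa^2}-\frac{\gamma'}{2\gamma}\frac w\kappa,\\
\Big(\frac{w'}{\kappa^2}\Big)'&=\kappa\,\frac w\kappa+\frac{Vw}{\kappa^2}+\Big(\tau-\frac{iE}\gamma\Big)v-\frac{iP\psi}\gamma-\frac{\gamma'}\gamma\frac{w'}{\kappa^2}.
\end{aligned}
$$
In each line, all terms after the first are $O(\Theta|Y|)$. This gives the equations for $p_\pm$.

Subtracting the last line from the equation for $\psi''$ gives
$$\chi'=Q_\mu\psi+\frac{iE}\gamma\tilde v-\frac{Vw}{\kappa^2}+\frac{\gamma'}\gamma\frac{w'}{\kappa^2}.$$
This proves (3.4). Differentiating $\mathcal E$ and using (3.4) gives (3.5). ∎

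We take $\Theta=t^{-2}$ for $t\le t_0$ and $\Theta=t_0^{-2}$ for $t\ge t_0$.

**Lemma 5.** *For small $\varepsilon$, every admissible solution has $\mathcal E(t_0)\le0$.*

*Proof.* All norms are taken on $[t_0,R)$, and constants may depend on $t_0$. On this interval (3.3) holds and $Q_\mu=Q+O(\varepsilon^2)$. By (3.1), $\operatorname{Re}(\kappa\dot r)\gtrsim\varepsilon^{-3}$.

Put $y=(\psi,\chi)$ and $y_*=(\psi_*,\psi_*')$. By (3.4), $y$ solves the first-order form of $\psi''=Q\psi$ with a source $O(|p|+\varepsilon^2|y|)$. Therefore, for some $c\in\mathbb C$,
$$y=cy_*+\tilde y,\qquad \|\tilde y\|_{L^1}+\|\tilde y\|_{L^\infty}\lesssim\|p\|_{L^1}+\varepsilon^2\|y\|_{L^1}. \tag{3.6}$$
For $R<\infty$, choose $c$ so that $\tilde y(R)=0$, and use Gronwall's inequality. For $R=\infty$, use the exponentially decaying Green's function, which exists because $Q\to k^2>0$.

Set
$$K=|c|+|p_-(t_0)|,\qquad I=\|y\|_{L^1}+\|p\|_{L^1}<\infty .$$
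Integrating the equation for $p_-$ forwards gives
$$\|p_-\|_{L^\infty}\lesssim K+I,\qquad \|p_-\|_{L^1}\lesssim\varepsilon^3(K+I).$$
At a wall, the conditions $\psi=\psi'=v=0$ give
$$|p_+(R)|\le|p_-(R)|+2|\chi(R)|\lesssim K+I .$$
If $R=\infty$, then $p_+\to0$. In both cases, integrating backwards gives $\|p_+\|_{L^1}\lesssim\varepsilon^3(K+I)$.

With (3.6), this yields $I\lesssim K+\varepsilon^2I$, so $I\lesssim K$. Consequently $\|p\|_{L^1}\lesssim\varepsilon^3K$ and $\|\tilde y\|_{L^\infty}\lesssim\varepsilon^2K$. The backward Duhamel formula now gives
$$|p_+(t_0)|\lesssim\varepsilon^3K+\varepsilon^3\|y\|_{L^\infty}+\|p\|_{L^1}\lesssim\varepsilon^3K.$$
Thus
$$\mathcal E(t_0)=|c|^2\operatorname{Re}(\bar\psi_*\psi_*')(t_0)-t_0^2|p_-(t_0)|^2+O(\varepsilon^2K^2),$$
which is nonpositive by (3.2). ∎

**Proposition 6.** *If $t_0$ is small and $X$ is large, then for small $\varepsilon$ every admissible solution satisfies*
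$$\int_{\varepsilon X}^{2\varepsilon X}|Y|^2\,dt\le C_X\,\varepsilon^2\,|Y(\varepsilon X)|^2. \tag{3.7}$$

*Proof.* Work on $[\varepsilon X,t_0]$. The constants below are independent of $X$, $t_0$ and $\varepsilon$. Up to factors $1+O(X^{-2}+t_0^2)$,
$$\gamma=ir^2,\qquad \kappa=\varepsilon^{-3}e^{i\pi/4}r,\qquad Q_\mu=4r^{-4}.$$
So (3.3) holds, and $|\kappa|/\Theta\gtrsim X^3$.

Since $\dot r=e^{-i\phi}(1-it\dot\phi)$, the two numbers
$$e^{-2i\phi}\bar{\dot r}=e^{-i\phi}(1+it\dot\phi),\qquad t^4e^{-2i\phi}\dot r\,r^{-4}=e^{i\phi}(1-it\dot\phi)$$
have real part at least $2/5$. Moreover,
$$|\arg(\kappa\dot r)|\le\frac{5\pi}{12}+\frac1{10}+O(X^{-2}+t_0^2)\le\frac32<\frac\pi2.$$
Hence (3.5) gives
$$\dot{\mathcal E}\ge c\big(|\chi|^2+\Theta^2|\psi|^2+X^3|p|^2\big)-C|p||Y|-Ct_0|Y|^2\ge c'|Y|^2.$$
Integrate over $[\varepsilon X,t_0]$, and use Lemma 5 and the bound $|\mathcal E|\le\Theta^{-1}|Y|^2$. ∎

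From now on $t_0$ and $X$ are fixed, and constants may depend on them.

## 4. An invariant cone on the rotated ray

For small $\varepsilon$, the part $t\le2\varepsilon X$ of the contour is the segment $r=\varepsilon x/\omega$, $0<x\le2X$. On it,
$$\omega\gamma/\varepsilon^2=g+O(\varepsilon^2),\qquad g:=3+\varepsilon\zeta+e^{i\pi/6}x^2.$$
Put
$$\Phi=\Big(\psi,\ -\frac{2i\omega^2\varepsilon^2}{G(0)}v,\ -\frac{\varepsilon^4}{\omega^2}w\Big)^{T},\qquad
A=\begin{pmatrix}0&1&0\\0&0&1\\-2&g&0\end{pmatrix},\qquad
A^2=\begin{pmatrix}0&0&1\\-2&g&0\\0&-2&g\end{pmatrix}.$$
We have $\varepsilon^2\partial_x^2=\varepsilon^4\omega^{-2}\partial_r^2$, $\omega^3=-1$ and $E(0)G(0)=-4$. Since the coefficients are even in $r$, system (2.3) becomes
$$\varepsilon^2\Phi_{xx}=\Big(\varepsilon^2\,\frac{m^2-\frac14}{x^2}-A^2+O(\varepsilon^2)\Big)\Phi. \tag{4.1}$$
Define $\Xi_\pm=A\Phi\mp i\varepsilon\Phi_x$, so that $\Phi=\frac12A^{-1}(\Xi_++\Xi_-)$. Then
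$$\varepsilon\partial_x\Xi_\pm=\pm iA\,\Xi_\pm+\Big(\mp i\varepsilon^2\,\frac{m^2-\frac14}{x^2}+O(\varepsilon x+\varepsilon^2)\Big)\Phi. \tag{4.2}$$

The eigenvalues of $A$ are the roots of $\eta^3-g\eta+2=0$. They are non-real when $g$ is non-real, and simple unless $g^3=27$. Near $g=3$,
$$\eta_{1,2}=1\pm\sqrt{(g-3)/3}+O(|g-3|),\qquad \eta_3=-2-\tfrac29(g-3)+O(|g-3|^2).$$

Let $S$ be large and $\delta S\le x\le2X$. Then $g-3=e^{i\pi/6}x^2(1+O(S^{-2}))$. Label the roots continuously. The expansions above and compactness give
$$
\begin{gathered}
\operatorname{Im}\eta_1\asymp x,\qquad -\operatorname{Im}\eta_2\asymp x,\qquad -\operatorname{Im}\eta_3\asymp x^2,\\
|\eta_1-\eta_2|\asymp x,\qquad|\eta_{1,2}-\eta_3|\asymp1,\qquad \partial_x\eta_j=O(1),
\end{gathered}
$$
with constants independent of $S$ and $\varepsilon$.

Write $\Xi_\pm=\sum_ja_j^\pm e_j$, where $e_j=(1,\eta_j,\eta_j^2)^T$ are the eigenvectors of $A$. The rows of $(e_1,e_2,e_3)^{-1}$ have sizes $O(1/x)$, $O(1/x)$ and $O(1)$. Both $\varepsilon\partial_xe_j$ and the bracket in (4.2) are $O(\varepsilon)$. Since $\varepsilon/x^2\le S^{-2}$, we obtain
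$$\big|\varepsilon\partial_xa_j^\pm\mp i\eta_ja_j^\pm\big|\le CS^{-2}\,|\operatorname{Im}\eta_j|\,|a|. \tag{4.3}$$
Amplitude vectors carry the maximum norm. We split the amplitudes into growing and decaying ones:
$$a^u=(a_2^+,a_1^-,a_3^+),\qquad a^s=(a_1^+,a_2^-,a_3^-).$$

**Proposition 7.** *For each sufficiently large $S$ and all small $\varepsilon$, the admissible space at $x=\delta S$ is a graph*
$$a^u=\mathcal R(\zeta)a^s,$$
*where $\mathcal R$ is holomorphic and $\|\mathcal R\|_{\ell^\infty\to\ell^\infty}\le1/2$.*

*Proof.* Take $S$ so large that $CS^{-2}<1/2$ in (4.3), and consider a nonzero solution.

Where $|a^u|\ge|a^s|/2$, we have $|a|\le2|a^u|$. Applying (4.3) to the largest components of $a^u$ shows that $|a^u|$ has a positive right derivative. Where $|a^u|=|a^s|/2$, the same argument shows that $|a^s|$ has a negative right derivative.

So if $|a^u|\ge|a^s|/2$ at $x=\delta S$, this inequality persists up to $2X$, and $|a^u|$ increases. In particular,
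$$|a(x)|\ge|a(X)|/2\qquad\text{for }X\le x\le2X. \tag{4.4}$$

On $[X,2X]$ we have $|\gamma|\asymp\varepsilon^2$ and $|\kappa|\asymp\Theta\asymp\varepsilon^{-2}$. The definitions then give
$$\varepsilon^2|Y|\asymp|\Phi|+|\varepsilon\Phi_x|\asymp|a| .$$
For an admissible solution, (3.7) therefore reads
$$\int_X^{2X}|a|^2\,dx\lesssim\varepsilon|a(X)|^2 .$$
This contradicts (4.4) for small $\varepsilon$.

Hence every nonzero admissible solution has $|a^u|<|a^s|/2$ at $x=\delta S$. The admissible space is three-dimensional, and both it and the coordinates $a$ depend holomorphically on $\zeta$. The proposition follows. ∎

## 5. Regular solutions and the harmonic oscillator

Put $x=\delta s$ and
$$\Pi(s)=\tfrac13\big(\zeta+e^{i\pi/6}s^2\big),$$
so that $g=3+3\delta^2\Pi(s)$. Let $\varkappa$ be the square root of $\Pi(S)$ with positive imaginary part. In this section, primes on $f$ denote $d/ds$.

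**Proposition 8.** *Fix a large $S$. For small $\varepsilon$, the regular solutions can be parametrised linearly by $c\in\mathbb C^3$, holomorphically in $\zeta$, with the following property. Let*
$$f''+\Pi f=0,\qquad f(0)=c_1,\qquad f'(0)=ic_2. \tag{5.1}$$
*After each amplitude is multiplied by a unimodular constant independent of $\zeta$ and $c$, we have at $x=\delta S$*
$$
\begin{aligned}
a^u&=\Big(\tfrac12\big(f+\tfrac i\varkappa f'\big)(S),\ \ \tfrac12\big(f-\tfrac i\varkappa f'\big)(-S),\ \ c_3\Big)+O_S(\delta^{1/2}|c|),\\
a^s&=\Big(\tfrac12\big(f-\tfrac i\varkappa f'\big)(S),\ \ \tfrac12\big(f+\tfrac i\varkappa f'\big)(-S),\ \ c_3\Big)+O_S(\delta^{1/2}|c|).
\end{aligned}\tag{5.2}
$$

*Proof.* Constants may depend on $S$.

*Step 1: block diagonalisation.* The matrix
$$J_0(g)=\Big(\frac{e_1+e_2}2,\ \frac{e_1-e_2}{\eta_1-\eta_2},\ e_3\Big)$$
is symmetric in $\eta_1,\eta_2$, so it is holomorphic near $g=3$. At $g=3$ its columns are $(1,1,1)^T$, $(0,1,2)^T$ and $(1,-2,4)^T$, so it is invertible.

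Let $J=J_0(g)\operatorname{diag}(1,\delta,1)$, and write $\eta_{1,2}=\eta_0\pm d$. Then $\eta_0=1+O(\delta^2)$ and $d^2=\delta^2\Pi+O(\delta^4)$. Hence
$$J^{-1}AJ=\begin{pmatrix}\eta_0&\delta&0\\d^2/\delta&\eta_0&0\\0&0&\eta_3\end{pmatrix}=D+\delta B(s)+O(\delta^2),$$
where
$$D=\operatorname{diag}(1,1,-2),\qquad B=\begin{pmatrix}0&1&0\\\Pi&0&0\\0&0&0\end{pmatrix}.$$
Conjugation by $J$ increases norms by at most a factor $O(1/\delta)$, and $J^{-1}\partial_sJ=O(\delta)$. The singular term in (4.2) is scalar. So $z_\pm=J^{-1}\Xi_\pm$ satisfies
$$\partial_sz_\pm=\pm i(\delta^{-1}D+B)z_\pm+O(\delta s^{-2})\big(|z_+|+|z_-|\big),\qquad0<s\le S. \tag{5.3}$$

*Step 2: the Bessel region $s\le\delta^{1/2}$.* Put $\xi=s/\delta$, $J_*=J_0(3)\operatorname{diag}(1,\delta,1)$ and $\Psi=J_*^{-1}\Phi$. We have $J_*^{-1}J=\mathrm{Id}+O(\delta)$, and (4.1) gives
$$\Psi_{\xi\xi}=\big((m^2-\tfrac14)\xi^{-2}-D^2+O(\delta)\big)\Psi.$$
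Let $j(\xi)$ be $\sqrt{\pi\xi/2}$ times the Bessel function of the first kind of order $|m|$. Without the $O(\delta)$ term, the regular solutions are
$$\Psi^0=\big(c_1j(\xi),\ c_2j(\xi),\ -\tfrac12c_3j(2\xi)\big)^T.$$

Define $\Psi$ by the Volterra equation from $0$ with free term $\Psi^0$. Let $\varrho(\xi)=\min(\xi,1)^{|m|+1/2}$. The standard Bessel bounds show that the variation-of-constants kernel is $O(\varrho(\xi)/\varrho(\xi'))$ for $\xi'\le\xi$. Its $\xi$-derivative obeys the same bound when $\xi\ge1$.

On $(0,\delta^{-1/2}]$, the Volterra operator therefore has norm $O(\delta^{1/2})$ for the norm $\sup|\Psi|/\varrho$. This produces all regular solutions, holomorphically in $\zeta$. At $\xi=\delta^{-1/2}$, both $\Psi-\Psi^0$ and its derivative are $O(\delta^{1/2}|c|)$.

For a real constant $\theta_m$,
$$j(\xi)=\cos(\xi-\theta_m)+O(1/\xi),\qquad j'(\xi)=-\sin(\xi-\theta_m)+O(1/\xi).$$
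At $\xi=\delta^{-1/2}$ we have $z_\pm=D\Psi\mp i\Psi_\xi+O(\delta|c|)$. Thus
$$z_\pm=\big(e^{\pm i(\xi-\theta_m)}c_1,\ e^{\pm i(\xi-\theta_m)}c_2,\ e^{\mp i(2\xi-\theta_m)}c_3\big)^T+O(\delta^{1/2}|c|).$$

*Step 3: the region $\delta^{1/2}\le s\le S$.* The matrix $D$ is real and commutes with $B$. So multiplying $z_\pm$ by the unitary matrix $e^{\mp iDs/\delta}$ removes the large term in (5.3). The error coefficient has integral $O(\delta^{1/2})$ over this interval.

The remaining systems have matrices $\pm iB(s)$. Since $B$ is even, their solutions with value $c$ at $s=0$ are $(f(\pm s),-if'(\pm s),c_3)$. By Gronwall's inequality,
$$z_\pm(S)=\Big(e^{\pm i(S/\delta-\theta_m)}\big(f(\pm S),-if'(\pm S)\big),\ e^{\mp i(2S/\delta-\theta_m)}c_3\Big)+O(\delta^{1/2}|c|).$$
Finally,
$$z_\pm=\big(a_1^\pm+a_2^\pm,\ (d/\delta)(a_1^\pm-a_2^\pm),\ a_3^\pm\big),$$
and $d/\delta=\varkappa+O(\delta^2)$ at $s=S$. Solving for the amplitudes gives (5.2). ∎

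### Proof of Theorem 1

Put
$$\beta=\frac{e^{-5\pi i/12}}{\sqrt3},\qquad \alpha=\frac14-\frac{\zeta}{12\beta}.$$
Then $\operatorname{Re}\beta>0$ and $\varkappa=i\beta S(1+O(S^{-2}))$. Equation (5.1) is the complex harmonic oscillator equation $f''=(\beta^2s^2-\zeta/3)f$. Its even and odd solutions are
$$f_0=e^{-\beta s^2/2}\,{}_1F_1(\alpha;\tfrac12;\beta s^2),\qquad f_1=2\beta^{1/2}s\,e^{-\beta s^2/2}\,{}_1F_1(\alpha+\tfrac12;\tfrac32;\beta s^2).$$

We use the classical asymptotics [DL, §13.7]. For fixed $c>0$, as $z\to\infty$ along a ray in the open right half-plane,
$${}_1F_1(\alpha;c;z)=\Gamma(c)\,e^zz^{\alpha-c}\big(1/\Gamma(\alpha)+o(1)\big),$$
locally uniformly in $\alpha\in\mathbb C$. The $z$-derivative has the same asymptotics. Set
$$\mathcal F=\sqrt\pi\,e^{\beta S^2/2}(\beta S^2)^{\alpha-1/2},\qquad \Gamma_0=\frac1{\Gamma(\alpha)},\qquad\Gamma_1=\frac1{\Gamma(\alpha+\frac12)}.$$
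The function $\mathcal F$ is holomorphic and nonvanishing in $\zeta$. As $S\to\infty$,
$$\frac{f_l(S)}{\mathcal F}\to\Gamma_l,\qquad \frac{if_l'(S)}{\varkappa\,\mathcal F}\to\Gamma_l\qquad(l=0,1).$$

Take the basis of regular solutions given by
$$(f,c_3)=(f_0/\mathcal F,\,0),\qquad(f_1/\mathcal F,\,0),\qquad(0,\,1).$$
Let $\mathcal U$ and $\mathcal S$ be the matrices whose columns are the corresponding vectors $a^u$ and $a^s$. By (5.2),
$$\mathcal U=\begin{pmatrix}\Gamma_0&\Gamma_1&0\\\Gamma_0&-\Gamma_1&0\\0&0&1\end{pmatrix}+o(1),\qquad \mathcal S=\begin{pmatrix}0&0&0\\0&0&0\\0&0&1\end{pmatrix}+o(1).$$
Here $o(1)$ is as small as we wish, uniformly in $|\zeta|\le M$, if $S$ is large and then $\varepsilon$ is small.

The unimodular constants in Proposition 8 do not affect the conclusion of Proposition 7. So $\zeta$ gives an eigenvalue exactly when $\mathcal U-\mathcal R\mathcal S$ is singular. The kernel of this matrix is isomorphic to the eigenspace. Since $\|\mathcal R\|\le1/2$, the function
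$$\frac{\det(\mathcal U-\mathcal R\mathcal S)}{1-\mathcal R_{33}}=-\frac2{\Gamma(\alpha)\Gamma(\alpha+\frac12)}+o(1)$$
is holomorphic in $\zeta$.

The leading term has simple zeros exactly at $\alpha=-n/2$ for $n\ge0$, that is, at $\zeta=3(2n+1)\beta=\zeta_n$. Fix arbitrarily small disjoint discs around $\zeta_0,\dots,\zeta_{n_0-1}$. By Rouché's theorem, for all small $\varepsilon$ the determinant has exactly one simple zero in each disc, and no other zero in $|\zeta|\le M$. At a simple zero the kernel is one-dimensional.

Since $\omega^{-1}\zeta_n=-(2n+1)\sqrt3\,e^{i\pi/4}$, undoing the normalisation gives (1.3). ∎

## 6. Applications

### 6.1 A test for (H3)

**Lemma 9.** *Assume (H1) and (H2). If $\operatorname{Re}(\dot rQ)>0$ along the curve $\Gamma$ of §3.1, which is real near the axis, then (H3) holds. In particular, (H3) holds if $\sigma>0$, $P\ge0$ and $EG\le0$ on $(0,R)$.*

*Proof.* Along $\Gamma$,
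$$\frac d{dt}\operatorname{Re}(\bar\psi_*\psi_*')=|\psi_*'|^2+\operatorname{Re}(\dot rQ)|\psi_*|^2>0.$$
The quantity $\operatorname{Re}(\bar\psi_*\psi_*')$ vanishes at $R$, so it is negative on $(0,R)$. Hence $|\psi_*|$ is bounded below by a positive constant near $0$. There $Q\sim h^2/(b^2r^4)$, so
$$(|\psi_*|^2)''\ge2Q|\psi_*|^2\gtrsim r^{-4}.$$
Thus $\psi_*$ is unbounded.

For the last statement, take $\Gamma$ real and put $y=k^2r^2/N$. Then
$$r^2V=N-\tfrac14-2y+3y^2\ge N-\tfrac7{12}\ge\tfrac5{12}N, \tag{6.1}$$
so $Q\ge V>0$. ∎

### 6.2 Proof of Theorem 2

**(a)** Since $\Omega=q\int_0^1e^{-yr^2}dy$,
$$\sigma'=2r\Big(|m|q\int_0^1ye^{-yr^2}dy-ke^{-r^2}\Big)\ge2b\,re^{-r^2}>0. \tag{6.2}$$
Also
$$E>0,\qquad G=-2(|m|-kq)e^{-r^2}<0,\qquad F=4(|m|q+kr^2)e^{-r^2},\qquad 0<\tau G\le4ke^{-r^2}.$$
Because $k<|m|q$, we get $P>0$. So (H1) and (H2) hold with the stated $h$ and $b$, and Lemma 9 gives (H3).

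**(b)** Here $h=1$ and $3q/8\le b\le q/2$. The normalised viscosity is
$$\varepsilon^6=16b^3\nu\le2q^3\nu .$$
It suffices to show that the proof of Theorem 1, with $n_0=1$, works for $\varepsilon$ below a threshold independent of $q\ge2$. Indeed, we then have
$$\operatorname{Re}\lambda_0=(\nu/4)^{1/3}\big(\tfrac32+O(\varepsilon)\big)\ge\nu^{1/3}/2 .$$

In normalised variables, with $L=1/(2b)\asymp1/q$, the formulas above give
$$
\begin{gathered}
k\asymp q^{-2},\qquad |\tau|\le2k,\qquad \sigma\asymp\min(r^2,q^2),\qquad |r\sigma'|\lesssim\sigma,\\
G=-2e^{-L^2r^2},\qquad E=2\,\frac{1-e^{-L^2r^2}}{L^2r^2},\qquad 0<P\lesssim(1+L^2r^2)e^{-L^2r^2},
\end{gathered}
$$
with absolute constants. The functions
$$(\sigma-r^2)/r^4,\quad E,\quad G,\quad P,\quad \tau,\quad V-(m^2-\tfrac14)/r^2$$
are even, holomorphic and uniformly bounded on the unit disc. Hence every step of Sections 3–5 except Lemma 5 is uniform in $q$, including the choice of $t_0$ and $X$.

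We now prove Lemma 5 uniformly in $q$. On $[t_0,\infty)$, take the contour to be real and use the weight
$$\Theta=c_0(t^{-1}+k),$$
where $c_0$ is fixed by $\Theta(t_0)=t_0^{-2}$. With constants depending only on $t_0$, we have
$$\gamma=i\sigma(1+O(\varepsilon^2)),\qquad \frac1\sigma\lesssim\Theta\lesssim1,\qquad \frac P\sigma\lesssim t^{-2},\qquad |tG'|\lesssim1 .$$
By (6.1), also $V\asymp\Theta^2$. So (3.3) holds.

Furthermore, $Q_\mu=Q+O(\varepsilon^2\Theta^2)$, $Q\ge V$ and $\operatorname{Re}\kappa/\Theta\gtrsim\varepsilon^{-3}$. By (3.5), $\dot{\mathcal E}\ge0$ for $\varepsilon$ below a uniform threshold. For an admissible solution, $\mathcal E\to0$ at infinity. Therefore $\mathcal E(t_0)\le0$. ∎

### 6.3 Proof of Theorem 3

**(a)** Write $k=\rho m$ and $\rho_*=W''(0)/(2\Omega(0))$. Then
$$E(0)G(0)=4m^2\Omega(0)^2\rho(\rho-\rho_*),$$
which is negative for $\rho$ strictly between $0$ and $\rho_*$. Each of the conditions $b\ne0$ and $\sigma(R)\ne0$ excludes at most one value of $\rho$.

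At a zero $r>0$ of $\sigma$, the hypothesis implies $W(r)\ne W(0)$. Such a zero is multiple only if $\rho$ is a critical value of
$$-\frac{\Omega-\Omega(0)}{W-W(0)} .$$
By Sard's theorem, these values form a null set. Fix $\rho$ between $0$ and $\rho_*$ outside all the exceptional values, and choose the sign of $m$ so that $b>0$. Then (H1) and (H2) hold.

The functions $\tau$, $\sigma/m$, $E/m$, $G/m$ and $P/m$ are independent of $m$. We may therefore use one curve $\Gamma$, as close to the real axis in $C^1$ as we wish, for all such $m$. On it,
$$Q=m^2(r^{-2}+\rho^2)+Q_1(r),$$
where $Q_1$ is independent of $m$, positive near $0$, and bounded on the rest of $\Gamma$. Since $\operatorname{Re}\big(\dot r(r^{-2}+\rho^2)\big)\ge\rho^2$, Lemma 9 gives (H3) for all large $|m|$.

**(b)** Here
$$\sigma=|k|r^2,\qquad E=2k\Omega_0<0,\qquad G=2(m+k\Omega_0)>0,\qquad F=0,\qquad\tau<0 .$$
So $P=-\tau G>0$. Hypotheses (H1) and (H2) are immediate, and Lemma 9 gives (H3). ∎
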